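\documentclass[12pt]{article}
\usepackage[a4paper,total={6.5in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\newcommand{\bb}{\mathfrak b}
\newcommand{\dd}{\mathfrak d}
\newcommand{\zz}{\mathfrak z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\HH}{\mathbb H}
\newcommand{\hh}{\mathsf h}
\newcommand{\nn}{\mathsf n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Lee--Huang--Yang term and the excitation spectrum\\ of Bose gases with three-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bosons with a bounded, repulsive three-body potential of finite range. In the Gross--Pitaevskii regime we determine the ground state energy up to an error $o(1)$, which includes a Lee--Huang--Yang term. We prove that the low excitation energies converge to those of Bogoliubov theory, and that the number of particles outside the condensate has a finite, explicit limit. In the thermodynamic limit we prove the second order energy expansion conjectured by Brooks.
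\end{abstract}

\section{Introduction}
We consider $N$ bosons at density $\rho:=N/L^3$ on the torus $\Lambda_L:=\mathbb R^3/L\mathbb Z^3$, described by
\[
H_{N,L}:=-\sum_{i}\Delta_{x_i}+\sum_{i<j<k}V(x_i,x_j,x_k)\qquad\text{on }L^2_{\rm sym}(\Lambda_L^N).
\]
Throughout, $V\ge0$ is bounded, measurable, symmetric, translation invariant and not almost everywhere zero. It vanishes when two of its arguments are further apart than some $r_0$. In the thermodynamic limit the object of interest is $e(\rho):=\lim_{N\to\infty}L^{-3}\inf\sigma(H_{N,L})$ at fixed $\rho$. In the Gross--Pitaevskii regime one takes $L=\sqrt N=1/\rho$ and studies $H_N:=NH_{N,\sqrt N}$, which is unitarily equivalent to the Hamiltonian on the unit torus with potential $NV(\sqrt N\,\cdot)$. We denote its eigenvalues by $E_N=E_N^{(1)}\le E_N^{(2)}\le\dots$.

Nam, Ricaud and Triay \cite{NRT1,NRT2} found the leading terms $E_N\sim\frac16\bb N$ and $e(\rho)\sim\frac16\bb\rho^3$, where $\bb=b_{\mathcal M}(V)$ is the three-body scattering energy, and proved condensation in the Gross--Pitaevskii regime. See \cite{JV,Vi} for other potentials and \cite{TV} for the dynamics. For smooth $V$, Brooks \cite{B2} identified the term of order $\sqrt N$ in $E_N$ with an error $O(N^{1/4})$, and showed that $O(\sqrt N)$ particles lie outside the condensate. To our knowledge these are the sharpest results so far. They leave open the Lee--Huang--Yang term and the second term of $e(\rho)$, both predicted in \cite[Remark 1]{B2}, and the spectral gap of order one conjectured in \cite{NRT3}. We settle these three questions. For two-body interactions, the corresponding results are due to \cite{BBCS} in the Gross--Pitaevskii regime and to \cite{YY,FS} in the thermodynamic limit.

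The coefficients in our expansions come from scattering problems for up to five particles. For a translation invariant function, $\int'$ is the integral with one point held fixed. Let $\mathcal D_n\subset\dot H^1(\mathbb R^{3n-3})$ consist of the real, symmetric, translation invariant functions of $n$ points, and put $D_n(t):=\frac1{n!}\int'\sum_i|\nabla_it|^2$. A colliding triple is written $X=(x_1,x_2,x_3)$, and further particles are written $Y=(y_1,\dots,y_j)$. For $1\le n-j\le3$ and functions $f,g$ of $(X;Y)$ we set
\[
(\Gamma_jt)(X;Y):=\sum_{S\subset X,\ |S|=n-j}t(S,Y),\qquad \la f,g\ra_V:=\frac1{6\,j!}\int'V(X)\,\bar fg .
\]
The scattering energy is given by
\[
\tfrac16\bb:=\min_{t\in\mathcal D_3}\big\{D_3(t)+\|1+t\|_V^2\big\}.
\]
We call the minimizer $t_3$ and put $p_0:=1+t_3$ and $\dd:=\frac12\int't_3^2$. The second coefficient is
\begin{equation}\label{e4}
e_4:=\min_{t\in\mathcal D_2}\big\{D_2(t)+2\la p_0,\Gamma_0t\ra_V\big\}+\min_{t\in\mathcal D_4}\big\{D_4(t)+\|\Gamma_1t_3+t\|_V^2\big\}.
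\end{equation}
We call the minimizers $t_2,t_4$ and put $p_1:=\Gamma_1t_3+t_4$. The third coefficient is
\begin{align}
e_5:={}&\min_{t\in\mathcal D_3}\big\{D_3(t)+\|\Gamma_0t_2+t\|_V^2+2\la p_1,\Gamma_1t\ra_V\big\}+2\la p_1,\Gamma_1t_2\ra_V\nonumber\\
&+\min_{t\in\mathcal D_5}\big\{D_5(t)+\|\Gamma_2t_3+\Gamma_2t_4+t\|_V^2\big\}-\tfrac12\bb\dd .\label{e5}
\end{align}
We call the minimizers $s_3,t_5$ and put $q_0:=\Gamma_0t_2+s_3$ and $p_2:=\Gamma_2t_3+\Gamma_2t_4+t_5$. Finally, with $p$ running through $2\pi\mathbb Z^3\setminus\{0\}$, let
\[
\epsilon_p:=\sqrt{|p|^4+2\bb|p|^2},\qquad \zz:=\lim_{x\to0}\Big(\sum_p\frac{e^{ip\cdot x}}{|p|^2}-\frac1{4\pi|x|}\Big),
\]
where the sum is the Green function of the unit torus.

\begin{thm}\label{T1}
As $N\to\infty$ we have $E_N=\mathcal E_N+o(1)$, where
\[
\mathcal E_N:=\frac\bb6N+e_4\sqrt N+e_5-\frac\bb2-\frac{\bb^2}4\zz+\frac12\sum_p\Big(\epsilon_p-|p|^2-\bb+\frac{\bb^2}{2|p|^2}\Big).
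\]
Let $0=\nu_1<\nu_2\le\dots$ be the finite sums $\sum_pn_p\epsilon_p$ with integers $n_p\ge0$, counted with multiplicity. Then $E_N^{(j)}-E_N\to\nu_j$ for every $j$.
\end{thm}

\begin{thm}\label{T2}
As $\rho\to0$ we have $e(\rho)=\frac16\bb\rho^3+e_4\rho^4+o(\rho^4)$.
\end{thm}

\begin{rem}
The quantities $\|\Gamma_1t_3\|_V^2$, $-D_2(t_2)$ and the energy gained by $t_4$ correspond to $\gamma$, $-\mu$ and $-\sigma$ in \cite{B2}. The closed formulas for $\mu$ and $\sigma$ in the introduction of the arXiv version of \cite{B2} differ from ours by symmetry factors. We use only \eqref{e4}, and no result of \cite{B2}. Theorem \ref{T1} suggests that the next term of $e(\rho)$ is $\big(e_5+\frac{2\sqrt2}{15\pi^2}\bb^{5/2}\big)\rho^5$. We do not prove this.
\end{rem}

\textbf{Proof strategy.} We complete squares in both the kinetic and the potential energy. This idea comes from \cite{B1,BBCO,B2}, and for the potential energy from \cite{BFS,FS}. We first choose the operator subtracted in the potential square, and then solve for the one in the kinetic square so that the cross terms cancel. The remaining errors are partial Wick contractions, which a single power counting controls.

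This is done twice. First we work in boxes of side $\rho^{-0.7}$, where no a priori information on condensation is needed. We average over their position, as in the sliding method of \cite{CLY,BFS}. Attaching the weight to the centre of mass of each cluster makes the localization error quadratic in the inverse box size. This gives the lower bound in Theorem \ref{T2}, and it shows that $o(\sqrt N)$ particles are excited in the Gross--Pitaevskii regime. With this input we repeat the argument on the whole torus, including five-particle correlations and keeping finitely many low modes as operators. The upper bounds use truncated exponentials of creation operators, related to the trial states of \cite{YY,BCS}.

The proof also gives the optimal rate of condensation. Let $\cN:=N-a_0^*a_0$.

\begin{thm}\label{T3}
For each $j$, the expectation of $\cN$ in normalized eigenvectors of $H_N$ with eigenvalue $E_N^{(j)}$ is bounded uniformly in $N$. In the ground state,
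\[
\lim_{N\to\infty}\la\cN\ra=\dd+\sum_p\frac{|p|^2+\bb-\epsilon_p}{2\epsilon_p}.
\]
\end{thm}

\textbf{Outline.} Theorem \ref{T2} is proved in Sections \ref{S2} and \ref{S3}. Section \ref{S4} derives a two-sided estimate for $H_N$, from which Theorems \ref{T1} and \ref{T3} follow in Sections \ref{S5} and \ref{S6}. Section \ref{S7} contains the estimates on the scattering solutions. Appendix \ref{SA} provides two lemmas on Fock space, and Appendix \ref{SB} a localization in $\cN$.

\subsection{The few-body Problems}
Hardy's inequality in the variable $x_1-x_2$ gives the first of the bounds
\begin{equation}\label{hardy}
\|\Gamma_jt\|_V^2\le CD_n(t)\quad(n-j\ge2),\qquad \|\Gamma_jt\|_V^2\le C\int'|t|^2\quad(n-j=1),
\end{equation}
and the second is immediate. By the Sobolev and Poincar\'e inequalities, \eqref{hardy} also holds on the torus for $t$ with mean zero, uniformly in $L$.

For a function $p$ of $(X;Y)$, define the symmetric function $S_np$ of $n$ points by $\frac1{n!}\int't\,S_np=\la p,\Gamma_jt\ra_V$. Thus $S_np$ arises from $Vp$ by integrating out points of $X$ and symmetrizing. The Euler--Lagrange equations read
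\begin{equation}\label{EL}
\Delta t_3=S_3p_0,\quad \Delta t_2=S_2p_0,\quad \Delta t_4=S_4p_1,\quad \Delta s_3=S_3q_0+S_3p_1,\quad \Delta t_5=S_5p_2 .
\end{equation}
Testing each equation with its own solution gives $\frac16\bb=\la1,p_0\ra_V$, hence $\int'S_2p_0=\bb$, and also
\begin{align}
e_4={}&2\la p_1,\Gamma_1t_3\ra_V-\|p_1\|_V^2-D_4(t_4)-D_2(t_2),\label{d4}\\
e_5+\tfrac12\bb\dd={}&2\la q_0,\Gamma_0t_2\ra_V-\|q_0\|_V^2-D_3(s_3)+2\la p_1,\Gamma_1t_2\ra_V\nonumber\\
&+2\la p_2,\Gamma_2t_3+\Gamma_2t_4\ra_V-\|p_2\|_V^2-D_5(t_5).\label{d5}
\end{align}

For translation invariant $F$, fix one point and let $\|F\|_\cA$ be the sum of the $L^2$ norms of $F$ over the unit cubes $Q$ of a lattice. Then
\begin{equation}\label{amal}
\sum_Q\sup_{k\in Q}|\widehat F(k)|^2\le C\|F\|_\cA^2 .
\end{equation}
For $F$ supported in one cube this follows from the Sobolev embedding and Plancherel's theorem, and in general from the triangle inequality.

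We write $\bar x$ for the centre of mass of a cluster, $\xi=(x_i-\bar x)_i$ for its relative coordinates, and $\la\xi\ra=(1+|\xi|^2)^{1/2}$. The following is proved in Section \ref{S7}.

\begin{lem}\label{L1}
We have $|t_3|\le C\la\xi\ra^{-4}$, $|\nabla t_3|\le C\la\xi\ra^{-5}$, $|t_2|\le C$ and $\|\la\xi\ra^2p_1\|_V<\infty$. In particular $\|\sqrt Vp_1\|_\cA<\infty$, and all terms in \eqref{e4} and \eqref{e5} are finite.
\end{lem}

\section{Second Order Lower Bound}\label{S2}
We write $a_X=a_{x_1}a_{x_2}a_{x_3}$, $|A|^2=A^*A$, and $\cK$ for the kinetic energy. The terms \emph{monomial} and \emph{vacuum part}, and the sizes $\beta_r$, are defined in Appendix \ref{SA}. Below, $\chi_R$ is a smooth radial function of $\xi/R$, equal to one for $|\xi|\le R/2$ and zero for $|\xi|\ge R$.

\begin{thm}\label{T4}
There is $c>0$ such that, as $\rho\to0$ and uniformly in $L\ge1/\rho$,
\[
H_{N,L}\ge\Big(\frac\bb6\rho^3+e_4\rho^4-o(\rho^4)\Big)L^3+c\sum_k\min\{|k|^2,\rho^2\}\,a_k^*a_k .
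\]
\end{thm}

\begin{proof}
\emph{Step 1: a local Hamiltonian.} Set
\[
\ell=\rho^{-0.7},\quad \ell'=\rho^{-0.69},\quad R=\rho^{-0.68},\quad s=\rho^{-0.35},\quad \eta=\rho^{1.1},\quad B=[-\ell/2,\ell/2]^3 .
\]
Let $\theta(x)=\frac12\chi(x/\ell)^{200}$, with a nonzero $\chi\in C_c^\infty((-\frac14,\frac14)^3)$ and $0\le\chi\le1$. Then $\theta_+:=\theta+\eta$ satisfies $\theta_+\le1$ and $|\nabla\theta_+|\le C\theta_+/\ell'$. Let $\zeta=s^{-3}\zeta_1(\cdot/s)$ for a probability density $\zeta_1\in C_c^\infty$.

On the Fock space over $B$ write $a_x=\alpha+b_x$, where $\alpha$ is $\ell^{-3/2}$ times the annihilator of the constant mode. Put $\cN_B=\int b^*b$, $\hh=1+\cN_B$ and
\[
h:=\int_B\theta_+|\nabla a_x|^2+\frac16\int\theta(\bar x)V|a_X|^2-\frac\bb2\rho^2\int\theta|a_x|^2 .
\]
We claim that for every $\epsilon>0$ and small $\rho$,
\begin{equation}\label{local}
h+C\rho^{1.8}\cN_B-\frac12\int|\zeta*(1_B\theta_+\nabla a)|^2\ge\Big(-\frac\bb3\rho^3+(e_4-2\epsilon)\rho^4\Big)\int\theta .
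\end{equation}
We first treat the sector with $\varrho\ell^3$ particles, where $\varrho\le5\rho$.

\emph{Step 2: completing the squares.} Replace $p_1$ in \eqref{d4} by a function $p$, and $t_4$ by $\Delta^{-1}S_4p$. Call the result $e'$. By \eqref{hardy} it depends continuously on $p$ in the norm $\|\cdot\|_V$. We can thus choose $p$ bounded, symmetric in $X$ and of finite range, with $|e'-e_4|\le\epsilon$. Define
\[
P(X):=p_0\,\alpha^3+\alpha^4\int p(X;y)b_y^*\,dy,\qquad \cG:=\frac16\int\theta(\bar x)Va_X^*P(X)=\sum_{n=0}^4\cG_n,
\]
where $\cG_n$ has degree $n$ in $b^*$. There are five terms of degree $n\ge2$. Each has the form $\frac{\cC}{n!}\int F\,b^*_{x_1}\cdots b^*_{x_n}$ with $F=\theta(\bar x)g+F'$, where
\[
(\cC,g)=(\alpha^{*(3-n)}\alpha^3,\,S_np_0),\ n=2,3,\qquad\text{or}\qquad(\cC,g)=(\alpha^{*(4-n)}\alpha^4,\,S_np),\ n=2,3,4 .
\]
Here $F'$ has finite range and $|F'|\le C\theta_+(\bar x)/\ell'$. For the leading term $g=S_3p_0$ we have $F'=0$.

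Let $\nabla_i^{\rm rel}=\nabla_i-\frac1n\sum_k\nabla_k$. Let $\Delta_{\rm rel}$ be the Laplacian at fixed $\bar x$, which acts in dimension $d=3n-3$. The vector field $j_i:=\nabla_i^{\rm rel}(\chi_R\Delta_{\rm rel}^{-1}F)$ is supported in the interior of $B^n$ and in $|\xi|\le R$. It satisfies
\begin{equation}\label{flux}
\sum_i\nabla_i\cdot j_i=F+W,\qquad |W|\le CR^{-d},\qquad |j|\le C\theta_+(\bar x)\la\xi\ra^{1-d}.
\end{equation}
Summing over the five terms, put
\[
J_x:=\sum\frac{\cC}{(n-1)!}\int j_1(x,Y)b_Y^*\,dY,\qquad \mathcal W:=\sum\frac{\cC}{n!}\int W\,b^*_{x_1}\cdots b^*_{x_n}.
\]
Integration by parts gives $\int\nabla a_x^*\cdot J_x=-\sum_{n\ge2}\cG_n-\mathcal W$. We complete both squares and discard $\frac16\int\theta V|a_X-P|^2$. For the kinetic square we use
\[
\int_B\theta_+|\nabla a-J/\theta_+|^2\ge\int|\zeta*(1_B\theta_+\nabla a-J)|^2\ge\frac12\int|\zeta*(1_B\theta_+\nabla a)|^2-\int|\zeta*J|^2 .
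\]
It remains to bound from below
\begin{equation}\label{rest}
2\Re(\cG_0+\cG_1-\mathcal W)-\int\frac{|J|^2}{\theta_+}-\frac16\int\theta V|P|^2-\int|\zeta*J|^2-\frac\bb2\rho^2\int\theta|a_x|^2 .
\end{equation}

\emph{Step 3: estimates.} Note that $\rho^4\ell^3=\rho^{1.9}$. We call a term negligible if it is bounded by $C\rho^{1.8}\cN_B+o(\rho^{1.9})$. We use $\hh\le C\rho\ell^3$ and $\alpha^*\alpha=\varrho-\cN_B/\ell^3$.

(a) Each term of $\mathcal W$ is bounded by $C\|\cC\|\ell^{3/2}R^{-d/2}\hh^{n/2}\le C\rho^2(\ell/R)^3\hh=C\rho^{1.94}\hh$, which is negligible.

(b) By \eqref{flux}, the kernels of $J/\sqrt{\theta_+}$ and $\zeta*J$ have $L^2$ norm $O(\ell^{3/2})$. By \eqref{young} their operator norms are at most $C\int_{|v|\le CR}\la v\ra^{-(d+1)/2}dv$. This is $O(R)$ for $n=2$ and $O(1)$ for $n\ge3$. The two monomials of $\sqrt{\theta V}P$ obey the bounds for $n=3$ and $n=4$. Hence
\[
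\beta_0\le C\rho^{0.95},\ \ \beta_1\le C\rho^2R\,\hh^{1/2}\quad(n=2),\qquad
\beta_0\le C\rho^{n/2}\ell^{3/2},\ \ \beta_r\le C\rho^{n/2}\hh^{r/2}\quad(n\ge3).
\]
For $r\ge1$ this gives $\beta_r^2\le C(\rho^{1.8}\cN_B+\rho^{2.6})$. The products $\beta_r\beta_0'$ allowed in Lemma \ref{wick} are at most $C\rho^{2.45}\hh$. So only vacuum parts matter in the three squares in \eqref{rest}.

(c) Omitting the projections onto non-constant functions increases the vacuum parts. Replacing $\alpha,\alpha^*$ by $\sqrt\varrho$ costs $C\rho^2\hh$. For $|\xi|\le R$, the identity $a^2/b=2a-b+(a-b)^2/b$ and the bound on $\nabla\theta_+$ give
\[
\int\frac{\theta(\bar x)^2}{\theta_+(\bar x+\xi_1)}\,d\bar x=\int\theta+O\big(\ell^3(|\xi|^2/\ell'^2+\eta)\big).
\]
In the leading term $j=\theta(\bar x)\nabla(\chi_Rt_3)$. By Lemma \ref{L1}, its contribution is $\varrho^3D_3(t_3)\int\theta$ with relative error $O(\ell'^{-2}+\eta+R^{-4})=o(\rho)$. All other terms are $O(\rho^4\ell^3)$, so a relative error $o(1)$ suffices for them. Since $D_3(t_3,\Delta^{-1}S_3p)=-\la p,\Gamma_1t_3\ra_V$ for the bilinear form of $D_3$, we obtain
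\[
\int\frac{|J|^2}{\theta_+}+\frac16\int\theta V|P|^2\le\Big(\frac\bb6\varrho^3-e'\varrho^4\Big)\int\theta+\text{negligible}.
\]
The vacuum part of $\int|\zeta*J|^2$ is negligible. For $n=3$ it is $O(\rho^3\ell^3s^{-3})$, by Young's inequality from $L^1$ to $L^2$ in the first variable. For $n=2,4$ it is $o(\rho^4\ell^3)$, because convolution with $\zeta$ tends strongly to zero on $L^2$.

(d) Up to $O(\rho^2\hh)$ we have $\cG_0=\frac\bb6\varrho^3\int\theta$ and $\cG_1=\frac\bb2\alpha^{*2}\alpha^3\int\theta b^*$. To the same accuracy, the last term of \eqref{rest} is $-\frac\bb2\rho^2(\varrho\int\theta+2\Re\,\alpha\int\theta b^*)$. The sum of the terms linear in $b,b^*$ is bounded by
\[
C\rho^{3/2}\big(|\varrho-\rho|+\hh\ell^{-3}\big)\ell^{3/2}\hh^{1/2}\le\frac\bb{12}\rho(\varrho-\rho)^2\int\theta+C\rho^2\hh .
\]

Altogether the left side of \eqref{local} is at least
\[
\Big(-\frac\bb3\rho^3+\frac\bb6(\varrho-\rho)^2\big(\varrho+\tfrac32\rho\big)+e'\varrho^4-o(\rho^4)\Big)\int\theta .
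\]
This proves \eqref{local} for $\varrho\le5\rho$, and the bound is positive for $2\rho\le\varrho\le5\rho$. For $\varrho>5\rho$ we divide the particles into groups with densities in $[2\rho,5\rho]$ and drop the interactions between groups, as in \cite{LY}. All other terms in \eqref{local} are one-body operators. The left side is therefore positive, while the right side is negative.

\emph{Step 4: averaging.} Integrate the translates of \eqref{local} over $\Lambda_L$ and divide by $\int\theta$. The average of $h$ is at most $(1+C\eta)H_{N,L}-\frac\bb2\rho^2N$. The average of $\cN_B$ is a Fourier multiplier bounded by $C\min\{1,\ell^2|k|^2\}$. By Cauchy--Schwarz in the translation parameter, the average of the convolution term is at least $c\int|\zeta*\nabla a|^2$. This dominates the multiplier $c|k|^2$ on $|k|\le c/s$.

For these $k$, the error $C\rho^{1.8}\ell^2|k|^2=C\rho^{0.4}|k|^2$ is absorbed. For all other $k$ we have $\rho^{1.8}\le C\eta|k|^2$, and we use $\cK\le H_{N,L}$. This proves the assertion with $(1+C\eta)H_{N,L}$ on the left. Since $\eta=o(\rho)$ and $\epsilon$ is arbitrary, the theorem follows.
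\end{proof}

\section{Second Order Upper Bound}\label{S3}
We keep a coherent state on the whole torus and localize only its excitations.

\begin{proof}[Proof of Theorem \ref{T2}]
The lower bound is Theorem \ref{T4}. For the upper bound fix $\epsilon>0$ and $\lambda\ge1$. Put $\ell=\lambda/\rho$, $R=\rho^{-0.3}$ and $\varrho=\rho+\epsilon\rho^2$. After a Weyl transformation on Fock space, $a_x=\phi+b_x$ with $\phi=\sqrt\varrho$.

Choose smooth functions $t_2',t_4'$ of finite range at which the sum of the two functionals in \eqref{e4} is at most $e_4+\epsilon$. Put $\tau_2=\varrho t_2'$, $\tau_3=\chi_Rt_3$ and $\tau_4=t_4'$. In a cube of side $\ell$, let $\vartheta$ be a cutoff with bounded gradient that vanishes within distance $r_0$ of the boundary and equals one beyond distance $2r_0$. Define
\[
T:=\sum_{n=2}^4\frac{\varrho^{n/2}}{n!}\int\tau_n(x_1,\dots,x_n)\prod_i\vartheta(x_i)b^*_{x_i}.
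\]
Let $\Psi$ be $e^T\Omega$, truncated at $\log^2\rho$ particles and normalized. Here $\Omega$ is the vacuum of the $b_x$.

All kernels have range $O(R)$. By \eqref{young}, the monomials of $T_x$, $\nabla T_x$ and $\sqrt V\phi^{3-|S|}T_S$ therefore satisfy $\beta_0\le C_{\lambda,\epsilon}$ and $\beta_r\le C_\epsilon(\rho R)^{3/2}\hh^{r/2}$, where $(\rho R)^{3/2}=\rho^{1.05}$. So Lemma \ref{rec} and \eqref{expo} apply, and all partial contractions are $o(\rho)$. Up to logarithms, each factor $T_S$ has size $\rho^{3/2}$ at fixed positions. Hence $\int V\|\mathcal Q_X\Psi\|^2=O(\rho^3|\log\rho|^C)$, and $\mathcal Q_X$ changes the energy by $o(\rho)$.

The energy in the cube is thus given by the vacuum parts. The cutoff $\vartheta$ changes these by $O(\rho^3\ell^2)$, with a leading constant independent of $\lambda$ and $\epsilon$. Up to this error and $o(\rho)$, the energy is $\ell^3$ times
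\[
\sum_n\varrho^nD_n(\tau_n)+\varrho^3\|p_0+\Gamma_0\tau_2\|_V^2+\varrho^4\|\Gamma_1\tau_2+\Gamma_1\tau_3+\tau_4\|_V^2\le\frac\bb6\rho^3+\big(e_4+C\epsilon+o(1)\big)\rho^4 .
\]
Here we used $D_3(\tau_3)=D_3(t_3)+O(R^{-4})$.

Now fill $\Lambda_L$ with such cubes, and take the product of the states $\Psi$, with $\Omega$ in the leftover region. On an interacting triple that crosses a boundary, $a_X$ acts as $\varrho^{3/2}$. These triples cost another $O(\rho^3\ell^2)$ per cube. As $L\to\infty$, the energy density is at most $\frac\bb6\rho^3+(e_4+C\epsilon+C/\lambda+o(1))\rho^4$.

Since the kernels have range $O(R)$, we have $\|\int T_x\,dx\,\Psi\|=O(R^{3/2}|\log\rho|^C)$. The mean particle number in a cube is therefore $\varrho\ell^3+O(|\log\rho|^C)$, which exceeds $\rho\ell^3$. By the law of large numbers, the state has at least $\rho L^3$ particles with probability tending to one. As $V\ge0$, the ground state energy is non-negative and non-decreasing in $N$. So the same bound holds for $e(\rho)$. Finally let $\epsilon\to0$ and $\lambda\to\infty$.
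\end{proof}

\section{Refined Correlation Structure}\label{S4}
From now on $L=\sqrt N=1/\rho$ and $H:=H_{N,L}=H_N/N$. We use two parameters $K$ and $R$. First $N\to\infty$, then $K\to\infty$, and last $R\to\infty$. Constants $C$ may depend on $R$, and constants $C_K$ also on $K$. The symbol $o(1)$ refers to fixed $K$ and $R$. The symbol $\varepsilon_R$ denotes a quantity independent of $N$ and $K$ that vanishes as $R\to\infty$.

Call $k\in2\pi\rho\mathbb Z^3$ \emph{low} if $|k|\le\kappa:=K\rho$, and \emph{high} otherwise. Split
\[
a_x=\phi_x+b_x,\qquad \phi_x=\sum_{k\ \rm low}e^{ik\cdot x}z_k,\qquad z_k=L^{-3/2}a_k,\qquad\alpha=z_0 .
\]
Accordingly $\cK=\cK_l+\cK_h$ and $\cN=\cN_l+\cN_h$. Put $\nn=1+\cN$ and $\hh=1+\cN_h$.

Fix any sequence $\delta_N\to0$, and call a state \emph{admissible} if it lies in the subspace $\cN\le\delta_NL$. On this subspace
\[
u:=(\rho\hh)^{1/2}=o(1),\qquad w:=\rho\,\nn^{1/2}=o(1).
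\]
As in \cite{LNSS}, we identify states with vectors in the Fock space $\mathcal F_l\otimes\mathcal F_h$ of the nonzero modes. Then $\alpha$ and $\alpha^*$ act as $\sqrt\rho\,(1+O(w^2))$. The operators $z_k,z_k^*$ with $k\neq0$, which we call \emph{$z$-factors}, are $O(\sqrt\rho\,w)$.

Let $\bar p_0=p_0+\rho q_0$. Let $\bar p_1$ be $p_1$ restricted to $|\xi|\le L^{2/3}$, and $\bar p_2$ be $p_2$ restricted to $|\xi|\le R$. With $\phi_X=\phi_{x_1}\phi_{x_2}\phi_{x_3}$, define
\[
P(X):=p_0\phi_X+\rho q_0\alpha^3+\sum_{j=1}^2\frac{\alpha^{3+j}}{j!}\int\bar p_j(X;Y)b_Y^*\,dY,\qquad \frac16\int Va_X^*P(X)=:\sum_{n=0}^5\cG_n ,
\]
where $\cG_n$ has degree $n$ in $b^*$. Let $G_L$ be the inverse of $-\Delta$ on $\Lambda_L^n$, restricted to modes in which all $n$ momenta are high. Let $T$ be obtained from $\sum_{n\ge1}\cG_n$ by applying $-G_L$ to each kernel. With $T_x=[b_x,T]$ this means
\[
\int\nabla b_x^*\cdot\nabla T_x=[\cK_h,T]=-\sum_{n\ge1}\cG_n .
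\]
Expanding the squares therefore gives the exact identity
\begin{align}
H&=\mathcal S+\cK_l+2\Re\cG_0-\int|\nabla T_x|^2-\frac16\int V|P|^2,\label{id}\\
\mathcal S&:=\int|\nabla(b_x-T_x)|^2+\frac16\int V|a_X-P|^2 .\nonumber
\end{align}

Setting $\phi=\phi^*=\sqrt\rho$ turns $\cG_n$ into $\frac{\rho^{n/2}}{n!}\int g_nb^*_{x_1}\cdots b^*_{x_n}$ for $n\ge2$, where
\begin{equation}\label{gn}
\begin{aligned}
g_2&=\rho S_2\bar p_0+\rho^2S_2\bar p_1+O(\rho^3),& g_3&=S_3\bar p_0+\rho S_3\bar p_1+\rho^2S_3\bar p_2,\\
g_4&=S_4\bar p_1+\rho S_4\bar p_2,& g_5&=S_5\bar p_2 .
\end{aligned}
\end{equation}
The last term in $g_2$ comes from $\phi_X^*\bar p_2$ and is $O(\rho^3)$ in $\cA$. Put $\tilde t_n:=-G_Lg_n$. Let $\Pi$ project the variables $Y$ onto high momenta, and let $\zz_K:=\zz-\sum_{0<|p|\le K}|p|^{-2}$. The next lemma, in which all integrals are over the torus, is proved in Section \ref{S7}.

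\begin{lem}\label{L2}
(a) The number $\mathcal D_L:=2\rho^3\la1,\bar p_0\ra_V-\sum_j\rho^{3+j}\|\Pi\bar p_j\|_V^2-\sum_n\rho^nD_n(\tilde t_n)$ satisfies
\[
\Big|\rho^{-5}\mathcal D_L-\frac\bb6N-e_4\sqrt N-e_5-\frac{\bb\dd}2+\frac{\bb^2}4\zz_K\Big|\le\varepsilon_R+o(1).
\]
(b) With $\bar p_3=\bar p_4=0$,
\[
\sum_{j=0}^4\rho^{j-2}\Big\|\delta_{j0}+\sum_n\Gamma_j\tilde t_n-\Pi\bar p_j\Big\|_V^2\le\varepsilon_R+\frac CK+o(1).
\]
(c) We have $\frac12\int'\tilde t_3^{\,2}\to\dd$. For every triple $q$ of low momenta, $\sigma_q:=-e^{-iq\cdot X}G_L(e^{iq\cdot X}Vp_0)$ satisfies $\|\sigma_q-t_3\|_V\to0$.
\end{lem}

\subsection{Analysis of the Error Terms}
Let $T^\sharp:=\frac16\rho^{3/2}\int\tilde t_3\,b_X^*$. It acts on $\mathcal F_h$ only.

\begin{lem}\label{L3}
On admissible states, the last two terms of \eqref{id} differ from their vacuum parts by at most $\rho^2(CK^{-2}\hh+o(1)\nn)$. Moreover,
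\begin{equation}\label{sharp}
\int|T_x-T_x^\sharp|^2\le CK^{-1}\hh+o(1)\nn,\qquad \pm\Big(\int|T^\sharp_x|^2-\dd\Big)\le o(1)\hh .
\end{equation}
The first bound also holds for each degree separately, and the second needs only $\cN_h\le\delta_NL$.
\end{lem}

\begin{proof}
Each term of $T$ is a product $\cC$ of low-mode operators and powers of $\rho$, times an $n$-fold creation operator with kernel
\[
\tau=L^{3-3n}\sum_{k_1+\dots+k_n=q}\frac{\gamma(k)}{|k|^2}\,e^{ik\cdot x}\qquad(\text{all }k_i\text{ high}).
\]
Here $\gamma$ comes from the Fourier transform of $Vp_0$, $Vq_0$, $V\bar p_1$ or $V\bar p_2$, by fixing some arguments at low momenta and shifting others by low momenta. By Lemma \ref{L1} and \eqref{amal}, the suprema of $|\gamma|$ over unit cubes are uniformly square summable. Hence
\[
\|\nabla\tau\|^2\le CL^3\ \ (n\ge2),\qquad\|\tau\|^2\le CL^3\ \ (n\ge3),\qquad\|\tau\|^2\le CL^3/\kappa\ \ (n=2).
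\]
As an operator between two groups of variables, $\nabla_1\tau$ is block diagonal in the total momentum of one group. The squared Hilbert--Schmidt norm of a block is at most $L^{6-3n}\sum|\gamma|^2/|k|^2$, summed over a lattice of dimension $3n-6$. Thus $\|\nabla_1\tau\|_{\rm op}\le C$ for $n\ge3$, and $\|\nabla_1\tau\|_{\rm op}\le C/\kappa$ for $n=2$.

The coefficient $\cC$ is $O(\rho^{n/2})$ for $n\ge3$, $O(\rho^2)$ for $n=2$, and $O(\rho^{5/2})$ for $n=1$. Each $z$-factor improves this by $w$. For $n=1$ there are at least two $z$-factors, since a single low momentum cannot equal a high one. The monomials of $\nabla T_x$ therefore satisfy
\begin{equation}\label{table}
\begin{array}{lll}
n=1:&\beta_0\le C_Kw^2,&\\
n=2:&\beta_0\le C\rho^{1/2},&\beta_1\le CK^{-1}\rho\,\hh^{1/2},\\
n\ge3:&\beta_0\le C\rho^{(n-3)/2},&\beta_r\le C\rho^{n/2}\hh^{r/2}.
\end{array}
\end{equation}
For $n\ge2$, the monomials containing $z$-factors carry in total an extra factor $C_Kw$. The monomials of $\sqrt VP$ obey the last line with $n=3+j$, by Lemma \ref{L1} and \eqref{young}.

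We apply Lemma \ref{wick}. For $n\ge3$ and $1\le r\le n-1$ we have $\beta_r^2=o(\rho^2)\hh$, since $u=o(1)$. This settles all terms with $r,r'\ge1$.

Now let $r'=0$. If $n'=1$, the term is at most $o(1)w^2=o(\rho^2)\nn$. If $n'\ge2$, it is at most $C\rho^{3/2}u^r$, which is $O(\rho^{5/2})\hh$ for $r\ge2$. For $r=1$ and no $z$-factor, translation invariance makes the term a multiple of $\int b_y\,dy=0$ or of its adjoint. For $r=1$ with a $z$-factor, it is at most $C_K\rho^{3/2}uw\le C_K\rho^3\nn$. This proves the first assertion.

For \eqref{sharp} we estimate the monomials of $T_x$ one at a time. Since $x$ carries a high momentum, their $\beta_r$ are at most $\kappa^{-1}$ times those in \eqref{table}. So the partial contractions contribute $(CK^{-4}+o(1))\hh$, and $n=1$ contributes $o(1)\nn$. By the bounds on $\|\tau\|$, the vacuum parts are $O(1/K)$ for $n=2$ and $O(\rho)$ for $n\ge4$. For $n=3$, the coefficients of $T-T^\sharp$ are $O(\rho^{3/2}w)$. The vacuum part of $\int|T^\sharp_x|^2$ is at most $\frac12\int'\tilde t_3^{\,2}$, with equality because $\tilde t_3$ has only high momenta. Lemma \ref{L2}(c) completes the proof.
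\end{proof}

We label low modes by $p=k/\rho$ and define on $\mathcal F_l$
\[
\HH_K:=\sum_{0<|p|\le K}\Big\{(|p|^2+\bb)a_p^*a_p+\frac\bb2(a_p^*a_{-p}^*+a_pa_{-p})+\frac12(|p|^2+\bb-\epsilon_p)\Big\}.
\]
A Bogoliubov transformation $a_p=\sqrt{1+v_p^2}\,\tilde a_p-v_p\tilde a_{-p}^*$, with $v_p^2=(|p|^2+\bb-\epsilon_p)/(2\epsilon_p)$, gives $\HH_K=\sum\epsilon_p\tilde a_p^*\tilde a_p$. For large $K$ its lowest $j$ eigenvalues are $\nu_1,\dots,\nu_j$.

\begin{thm}\label{T5}
Let $\Psi$ be admissible and normalized, and put $\mathsf s:=N\la\mathcal S\ra$. For large $K$,
\begin{align}
\big|\la H_N\ra-\mathcal E_N-\mathsf s-\la\HH_K\ra\big|&\le\varepsilon_R+CK^{-1/2}(1+\mathsf s)+o(1)\la\nn\ra,\label{main}\\
\int\|(b_x-T_x^\sharp)\Psi\|^2&\le CK^{-1}(1+\mathsf s)+o(1)\la\nn\ra,\label{rigid}\\
|\la\cN_h\ra-\dd|&\le CK^{-1/2}(1+\mathsf s)+o(1)\la\nn\ra .\label{Nh}
\end{align}
\end{thm}

\begin{proof}
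Only high momenta occur in $b_x-T_x$, so $\int\|(b_x-T_x)\Psi\|^2\le K^{-2}\mathsf s$. Together with \eqref{sharp} this first gives $\la\hh\ra\le C+CK^{-2}\mathsf s+o(1)\la\nn\ra$, and then \eqref{rigid}. The triangle inequality in $L^2(dx)$ yields \eqref{Nh}.

By Lemma \ref{L3}, we may replace the last two terms of \eqref{id} by their vacuum parts. Then $H-\mathcal S-\cK_l$ becomes a translation invariant polynomial $U$ in the low modes, whose value at $\phi=\sqrt\rho$ is $L^3\mathcal D_L$. The part of $U$ coming from $n=1$ is $O(w^4)$ by \eqref{table}, and we discard it.

The leading terms of $U$ are those built from $p_0\phi_X$ alone, with $n=0$ or $n=3$. For triples $q,q'$ of low momenta with equal sum, they have the form
\[
L^3\,z^*_{q_1}z^*_{q_2}z^*_{q_3}z_{q_1'}z_{q_2'}z_{q_3'}\cdot\frac16\int'Ve^{i(q'-q)\cdot X}\big(2p_0-p_0^2+p_0\sigma_{q'}\big).
\]
By Lemma \ref{L2}(c), the last factor tends to $\la1,p_0\ra_V=\bb/6$. All other terms of $U$ have size $O(\rho)$.

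Every monomial of $U-\frac\bb6\int\phi_x^{*3}\phi_x^3$ thus has size $o(1)$, even before the gain from $z$-factors is counted. By translation invariance, none has exactly one $z$-factor. Setting $\phi=\sqrt\rho$ in this difference therefore costs only $o(1)w^2$:
\[
U=L^3\mathcal D_L+\frac\bb6\Big(\int\phi_x^{*3}\phi_x^3-1\Big)+o(\rho^2)\nn .
\]
We expand in the $z$-factors and use $a_0^{*3}a_0^3=N^3-3N^2(\cN+1)+O(N\nn^2)$. Terms with three or more $z$-factors are $O(w^3)$. This gives
\[
N\Big(\int\phi_x^{*3}\phi_x^3-1\Big)=-3(\cN+1)+9\cN_l+3\sum_{0<|p|\le K}(a_p^*a_{-p}^*+a_pa_{-p})+o(1)\nn .
\]
The summand in the definition of $\mathcal E_N$ is $O(|p|^{-4})$. With Lemma \ref{L2}(a) we conclude that $N(\cK_l+U)$ equals $\mathcal E_N+\HH_K-\frac\bb2(\cN_h-\dd)$, up to $\varepsilon_R+C/K+o(1)\nn$. Now \eqref{Nh} gives \eqref{main}.
\end{proof}

\section{Third Order Upper Bound}\label{S5}
\begin{lem}\label{L4}
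For every $j$ we have $E_N^{(j)}\le\mathcal E_N+\nu_j+o_{N\to\infty}(1)$.
\end{lem}

\begin{proof}
Let $\Phi$ be a unit vector in a fixed finite-dimensional subspace of $\mathcal F_l$ on which $\cN_l$ is bounded. We regard it as an $N$-particle state without high momenta. Define
\[
T^\circ:=\sum_{n=2}^5\frac{\alpha^n}{n!}\int\tilde t_n\,b^*_{x_1}\cdots b^*_{x_n}+\frac16\sum_{q\ne0}z_{q_1}z_{q_2}z_{q_3}\int e^{iq\cdot X}\sigma_q\,b_X^* ,
\]
where $q$ runs over triples of low momenta. The coefficients commute with each other and with $\phi$, and they do not increase $\cN_l$.

The proof of \eqref{sharp} applies to $T^\circ$. So Lemma \ref{rec}(a) holds with a constant independent of $K$ and $R$, once $K$ and then $N$ are large. Let $\Psi$ be $e^{T^\circ}\Phi$ truncated at $\cN_h\le\log^2\rho$. Then $\Psi$ is admissible for a suitable $\delta_N$, we have $\|\Psi\|\ge1$, and all moments of $\hh$ are bounded independently of $K$ and $R$. We claim that
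\begin{equation}\label{small}
N\la\Psi,\mathcal S\Psi\ra\le\varepsilon_R+C/K+o(1).
\end{equation}
In the following, $\lesssim$ allows powers of $|\log\rho|$ and constants depending on $K$, $R$ and the subspace.

By \eqref{expo}, the kinetic square is $\int\|\nabla(T^\circ_x-T_x)\Psi\|^2+O(\rho^\infty)$. The operators $T$ and $T^\circ$ differ only in terms coming from a factor $\phi^*$ in $a_X^*$. For $n\ge2$ these terms have $\beta_0\le C\rho^{1/2}$. In the difference they gain a factor $w$, either from a $z$-factor or from replacing $\alpha^*\alpha$ by $\rho$. For $n=1$ we have $\beta_0\le C_Kw^2$. Since $w\lesssim\rho$, the kinetic square is $\lesssim\rho^3$.

For the potential square we insert \eqref{expo} into $(a_X-P)\Psi$. We measure each term in $L^2(V\,dX)$, and must show that the total is small compared with $\rho$. The kernel bounds in Lemma \ref{L3} and \eqref{hardy} show that each $T^\circ_x$ has size $\lesssim\rho^{3/2}$, uniformly in $x$, and that each $T_S^\circ$ with $S\neq\emptyset$ has norm $\lesssim1$. There are four kinds of terms.
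\begin{itemize}
\item The terms in $\mathcal Q_X$ contain at least two factors $T^\circ_S$. Their norm is $\lesssim\rho^{3/2}$.
\item The remaining terms without $z$-factors add up to
\[
\sum_{j=0}^4\frac{\alpha^{3+j}}{j!}\int\Big(\delta_{j0}+\sum_n\Gamma_j\tilde t_n-\Pi\bar p_j\Big)b_Y^*\,dY\ \Psi .
\]
By Lemma \ref{L2}(b) and the moment bounds, the squared norm is at most $\rho^2(\varepsilon_R+C/K+o(1))$.
\item The terms with $z$-factors in $\phi_X+T_X^\circ-P$ are $\sum_{q\ne0}(1+\sigma_q-p_0)e^{iq\cdot X}z_{q_1}z_{q_2}z_{q_3}\Psi$. As $\cN_l$ is bounded, Lemma \ref{L2}(c) shows that their norm is $o(\rho)$.
\item The terms with $z$-factors in $\phi_{X\setminus S}T_S^\circ$, for $|S|=1,2$, contain at least one $\phi=O(\rho^{1/2})$ and gain a factor $w$. Their norm is $\lesssim\rho^{3/2}$.
\end{itemize}
This proves \eqref{small}.

On each fixed sector of $\cN_h$, replacing $\phi$ by $\sqrt\rho$ in $T^\circ$ changes $\Psi$ by $o(1)$. By Lemma \ref{rec}(a) we can sum over the sectors. Hence $\Psi=\Phi\otimes\Xi_N+o(1)$ in norm, with $\Xi_N\in\mathcal F_h$ independent of $\Phi$. Since $\cN_l$ is bounded, $\la\Psi,\HH_K\Psi\ra/\|\Psi\|^2=\la\Phi,\HH_K\Phi\ra+o(1)$.

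The map $\Phi\mapsto\Psi$ is linear and injective. Choose a $j$-dimensional subspace on which $\la\Phi,\HH_K\Phi\ra\le\nu_j+1/K$. The lemma follows from \eqref{main}, \eqref{small} and the min--max principle, on letting $N$, $K$ and $R$ tend to infinity in this order.
\end{proof}

\section{Third Order Lower Bound}\label{S6}
\begin{proof}[Proof of Theorem \ref{T1}]
Fix $j$. By Theorem \ref{T4} and Lemma \ref{L4}, there is a sequence $\gamma_N\to0$ such that each of the lowest $j$ eigenvalues $E$ of $H$ satisfies
\[
H-E\ge c\rho^2\cN-\gamma_N\rho .
\]
Choose $\delta_N\to0$ with $\delta_N\gg\gamma_N+L^{-1/4}$. Lemma \ref{agmon} then applies to all $M$ with $\delta_NL\le M\le N$. So the lowest $j$ eigenvectors have norm $O(L^{-\infty})$ on the subspace $\cN>\delta_NL$.

Let $\mathcal V$ be the projection of their span onto $\cN\le\delta_NL$. The projection commutes with $\cK$, and the interaction has norm $O(N^3)$. Hence $\mathcal V$ has dimension $j$, and its unit vectors satisfy $\la H_N\ra\le E_N^{(j)}+o(1)$.

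By \eqref{Nh} and $\cN_l\le C(\HH_K+1)$, we have $\la\nn\ra\le C(1+\mathsf s+\la\HH_K\ra)$. For large $K$, \eqref{main} and Lemma \ref{L4} then give
\begin{equation}\label{apriori}
\mathsf s+\la\HH_K\ra+\la\nn\ra\le C_j\qquad\text{on }\mathcal V,
\end{equation}
with $C_j$ independent of $K$.

It remains to exclude extra low-energy states built from high momenta. Let $\Pi'$ be the projection in $\mathcal F_l$ onto the lowest $j-1$ eigenvectors of $\HH_K$. By counting dimensions, there is a unit vector $\Psi\in\mathcal V$ such that the component of $\Pi'\Psi$ with $\cN_h=0$ vanishes. The projection $\Pi'$ commutes with $b_x-T^\sharp_x$. By \eqref{sharp}, Lemma \ref{rec}(b) applies to $T^\sharp$. Together with \eqref{rigid} it gives
\[
\|\Pi'\Psi\|^2\le C\int\|(b_x-T_x^\sharp)\Psi\|^2\le C_j/K+o(1).
\]
Therefore $\la\HH_K\ra\ge\nu_j(1-C_j/K-o(1))$, and \eqref{main} yields
\[
E_N^{(j)}\ge\mathcal E_N+\nu_j-\varepsilon_R-C_jK^{-1/2}-o(1).
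\]
We let $N$, $K$ and $R$ tend to infinity and combine this with Lemma \ref{L4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The uniform bound is \eqref{apriori}, since the projection changes $\la\cN\ra$ by $O(L^{-\infty})$. For the projected ground state, Theorem \ref{T1} and \eqref{main} give $\la\HH_K\ra\le\varepsilon_R+CK^{-1/2}+o(1)$. Expressing $a_p$ through $\tilde a_p$ and using the triangle inequality, we find
\[
\Big|\la\cN_l\ra^{1/2}-\Big(\sum_{0<|p|\le K}v_p^2\Big)^{1/2}\Big|\le C\la\HH_K\ra^{1/2},
\]
with $C$ depending only on $\bb$. Adding \eqref{Nh} and taking the limits proves the formula.
\end{proof}

\section{Analysis of the Scattering Coefficients}\label{S7}
On translation invariant functions of $n$ points, $-\Delta$ is an elliptic operator with constant coefficients in the $d=3n-3$ variables $x_i-x_1$. Let $G$ be its inverse on $\mathbb R^d$.

\begin{proof}[Proof of Lemma \ref{L1}]
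Truncating the minimizer shows that $0\le p_0\le1$. So $S_3p_0$ and $S_2p_0$ are bounded with compact support, and \eqref{EL} gives the bounds on $t_3$ and $t_2$. In particular $\|\la\xi\ra^2\Gamma_1t_3\|_V<\infty$.

Let $f=\min\{\la\xi\ra,A\}^2$, so that $|\nabla f|\le2f/|\xi|$. We test the equation for $t_4$ with $f^2t_4$ and use Hardy's inequality in $\mathbb R^9$, whose constant is $49/4$:
\[
D_4(ft_4)+\|ft_4\|_V^2+\la f\Gamma_1t_3,ft_4\ra_V=\frac1{24}\int'|\nabla f|^2t_4^2\le\frac{16}{49}D_4(ft_4).
\]
Thus $\|ft_4\|_V\le\|f\Gamma_1t_3\|_V$. Letting $A\to\infty$ gives the weighted bound on $p_1$. Since $\la y\ra^{-2}\in\ell^2(\mathbb Z^3)$, Cauchy--Schwarz gives $\|\sqrt Vp_1\|_\cA<\infty$. Finiteness of \eqref{e4} and \eqref{e5} now follows from \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
By Lemma \ref{L1}, $\|p_1-\bar p_1\|_V=O(L^{-4/3})=o(\rho)$ and $\sqrt V\bar p_1\to\sqrt Vp_1$ in $\cA$. Also $\|p_2-\bar p_2\|_V\le\varepsilon_R$. The functions $g_n$ are bounded in $\cA$ and have range $O(L^{2/3})$.

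Let $G_L^0$ be the inverse of $-\Delta$ on the translation invariant functions with mean zero on the torus. By scaling, the kernels satisfy
\begin{equation}\label{green}
G_L^0(x)-G(x)=L^{2-d}\,\Phi_n(x/L),
\end{equation}
where $\Phi_n$ is smooth for $|x|_\infty<1$ and $\Phi_2(0)=\zz/2$. The operator $G_L$ differs from $G_L^0$ by the modes in which some momentum is low. For $n\ge3$, the sum over the other momenta converges by \eqref{amal}. Hence
\begin{equation}\label{lowleg}
D_n\big((G_L-G_L^0)g_n\big)\le C_K\rho^3\quad(n\ge3),\qquad\text{and likewise}\quad\|(1-\Pi)\bar p_j\|_V^2\le C_K\rho^3 .
\end{equation}

(a) By \eqref{green} and \eqref{lowleg}, $D_n(\tilde t_n)=D_n(Gg_n)+O(\rho^3)$ for $n\ge3$. For $n=2$ we have $\int'g_2=\rho\bb+O(\rho^2)$, and subtracting the low modes from \eqref{green} gives
\[
D_2(\tilde t_2)=D_2(Gg_2)+\tfrac14\bb^2\zz_K\rho^3+o(\rho^3).
\]
From \eqref{gn}, \eqref{EL} and \eqref{hardy} we obtain
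\begin{align*}
D_2(Gg_2)&=\rho^2D_2(t_2)-2\rho^3\big(\la q_0,\Gamma_0t_2\ra_V+\la p_1,\Gamma_1t_2\ra_V\big)+o(\rho^3),\\
D_3(Gg_3)&=D_3(t_3)-2\rho\big(\la q_0,t_3\ra_V+\la p_1,\Gamma_1t_3\ra_V\big)+\rho^2\big(D_3(s_3)-2\la\bar p_2,\Gamma_2t_3\ra_V\big)+o(\rho^2),\\
D_4(Gg_4)&=D_4(t_4)-2\rho\la\bar p_2,\Gamma_2t_4\ra_V+o(\rho),\\
D_5(Gg_5)&=D_5(t_5)+O(\varepsilon_R).
\end{align*}
Insert these into $\mathcal D_L$. The coefficient of $\rho^3$ is $\bb/6$. At order $\rho^4$ the terms containing $q_0$ cancel, because $p_0=1+t_3$, and what remains is \eqref{d4}. At order $\rho^5$ we find \eqref{d5}$\,-\frac14\bb^2\zz_K$, up to $\varepsilon_R+o(1)$.

(b) Let $n\ge3$. We replace $\tilde t_n$ first by $-G^0_Lg_n$, and then by $-Gg_n$ on a fundamental cell. By \eqref{lowleg}, \eqref{hardy} and Poincar\'e's inequality, the first step changes $\Gamma_j\tilde t_n$ in $\|\cdot\|_V$ by $O(\rho^{3/2})$ if $n-j\ge2$, and by $O(\rho^{1/2})$ if $n-j=1$. By \eqref{green}, the second step changes it by $O(L^{2-d+3j/2})$. Both errors are $o(\rho^{1-j/2})$ for $j\le2$.

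By \eqref{gn} and \eqref{EL}, in the norms $D_n^{1/2}$,
\[
-Gg_3=t_3+\rho s_3+o(\rho),\qquad -Gg_4=t_4+O(\rho),\qquad -Gg_5=t_5+O(\varepsilon_R).
\]
By \eqref{amal}, also $-Gg_3=t_3+O(\rho)$ in $L^2(\mathbb R^6)$. For $n=2$, \eqref{green} gives $\|\Gamma_0\tilde t_2-\rho\Gamma_0t_2\|_V=O(\rho^2)$. The bound on $\|\tau\|$ in the proof of Lemma \ref{L3} gives $\|\Gamma_1\tilde t_2\|_V^2\le C\rho/K$.

For $j=0,1,2$ the claim now follows from the definitions of $p_0$, $q_0$, $p_1$ and $p_2$. For $j=3,4$ the norms are bounded, by \eqref{hardy} and \eqref{amal}, and the prefactor $\rho^{j-2}$ tends to zero.

(c) The comparison in (b) shows that $\frac12\int'\tilde t_3^{\,2}\to\dd$ and $\|\sigma_0-t_3\|_V\to0$. The Fourier coefficients of $\sigma_q$ are $-\widehat{Vp_0}(k)/|k+q|^2$ when all components of $k+q$ are high, and zero otherwise. In the first case $|k|\le2|k+q|$. By \eqref{amal} and dominated convergence, $D_3(\sigma_q-\sigma_0)\to0$. We conclude with \eqref{hardy}.
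\end{proof}

\appendix
\section{Auxiliary Results}\label{SA}
Let $b_x$ be the annihilation field of a closed subspace of the one-particle space, and $\hh=1+\int b^*b$. A \emph{monomial of degree $n$} is a family
\[
A(Z)=\cC\int f(Z,Y)\,b_Y^*\,dY ,
\]
where $(Z,Y)$ consists of $n$ points, $Z$ is not empty, and $\cC$ acts on the orthogonal modes. Let $\|f\|_{\rm op}$ be the largest norm of $f$ as an operator from a nonempty group of the variables $Y$ to the remaining variables. Suppose that $|f|\le F$ with $F$ translation invariant, and let $v$ be the difference of the centres of mass of the two groups. By Young's inequality, the corresponding norm is at most
\begin{equation}\label{young}
C\int_{\mathbb R^3}\|F(v,\cdot)\|_{L^2(\text{internal coordinates})}\,dv .
\end{equation}
We define $\beta_0:=\|\cC\|\,\|f\|$ and $\beta_r:=\|\cC\|\,\|f\|_{\rm op}\,\hh^{r/2}$ for $r\ge1$.

All our operators change the relevant particle numbers by bounded amounts. It therefore suffices to bound them on joint eigenspaces of these numbers, and $\|\cC\|$ is understood in this sense. The Schur test turns such bounds into operator inequalities, at the cost of a constant.

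\begin{lem}\label{wick}
Let $A$ be a finite sum of monomials. Then $\int|A(Z)|^2dZ$ is the sum of its \emph{vacuum part}, in which all $b,b^*$ are contracted, and finitely many other terms. Each of these comes from two monomials of degrees $n,n'$, of which $r,r'$ operators are not contracted. Here $n-r=n'-r'$ and $r+r'\ge1$. The term is bounded by $C\beta_r\beta'_{r'}$.
\end{lem}

\begin{proof}
Contractions project the contracted variables $Y_0$ onto the subspace, which does not increase the norms of the kernels. By Wick's theorem, the expectation of each term is a multiple of
\[
\int\Big\la\int\overline{f'(Z,Y_0,Y')}\,b_{Y'}\,dY'\ \cC\Psi,\ \int\overline{f(Z,Y_0,Y)}\,b_Y\,dY\ \cC'\Psi\Big\ra\,dZ\,dY_0 ,
\]
with $r$ points in $Y$ and $r'$ points in $Y'$. Apply Cauchy--Schwarz and $\int\|b_Y\Psi\|^2dY\le\la\Psi,\hh^r\Psi\ra$.
\end{proof}

Next let $T=\sum_{n=2}^5T_n$, where $T_n$ has degree $n$ in $b^*$ and the coefficients commute with each other. Write $T_{n,x}=[b_x,T_n]$. Let $T_S$ be the iterated commutator of $T$ with the $b_x$, $x\in S$. Let $\Psi_m$ be the component of $\Psi$ with $m$ particles of type $b$.

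\begin{lem}\label{rec}
Assume that $\int\|T_{n,x}\Psi_m\|^2dx\le(C_1+10^{-6}m)\|\Psi_m\|^2$ for $m\le M$, on a subspace that is invariant under $T$. On this subspace the following hold, with $C$ depending only on $C_1$.

(a) If $\Psi=e^T\Phi$ and $\Phi=\Phi_0$, then $\|\Psi_m\|\le C2^{-m}\|\Phi\|$ for $m\le M$.

(b) If $\Psi_0=0$ and $\Psi_m=0$ for $m>M$, then $\|\Psi\|^2\le C\int\|(b_x-T_x)\Psi\|^2dx$.
\end{lem}

\begin{proof}
Let $\gamma_m$ be the norm of the $(m-1)$-particle component of $(b_x-T_x)\Psi$ in $L^2(dx)$. Then
\[
\sqrt m\,\|\Psi_m\|\le\gamma_m+(C_1+10^{-6}m)^{1/2}\sum_{n=2}^5\|\Psi_{m-n}\| .
\]
After division by $\sqrt m$, the coefficient of the sum is below $1/100$ for $m\ge m_1(C_1)$. In case (a) all $\gamma_m$ vanish, and induction gives the claim. In case (b) we use induction for $m<m_1$. For $m\ge m_1$ we take the $\ell^2$ norm in $m$ and absorb the sum.
\end{proof}

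Suppose that $a_x=\phi_x+b_x$, with $\phi$ commuting with $T$. Let $\Psi$ be $e^T\Phi$ truncated at $m\le\log^2\rho$. From $b_xe^T=e^T(b_x+T_x)$ we get
\begin{equation}\label{expo}
\nabla b_x\Psi=\nabla T_x\Psi,\qquad a_X\Psi=\Big(\phi_X+\sum_{\emptyset\ne S\subset X}\phi_{X\setminus S}T_S+\mathcal Q_X\Big)\Psi,
\end{equation}
up to truncation errors. Here $\mathcal Q_X$ is the sum of the terms $\phi_{x_3}T_{x_1}T_{x_2}$, $T_{x_1x_2}T_{x_3}$, their permutations, and $T_{x_1}T_{x_2}T_{x_3}$. The truncation errors involve only $\Psi_m$ with $m\ge\log^2\rho-16$. By Lemma \ref{rec}(a) they are $O(\rho^\infty)$ in our applications, in $L^2(dx)$ and $L^2(V\,dX)$ respectively.

\section{Localization in the Number of Excitations}\label{SB}
We iterate the localization formula of \cite{LS,LNSS}. This is possible because we apply it to exact eigenvectors. Recall that $H=H_{N,L}$ with $L=\sqrt N=1/\rho$.

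\begin{lem}\label{agmon}
Let $H\Psi=E\Psi$ with $\|\Psi\|=1$ and $E\le C$, and let $L^{3/4}\le M\le N$. Suppose that $H-E\ge c\rho^2M$ on the subspace $\cN\ge M/2$. Then $\|1(M\le\cN\le2M)\Psi\|\le C_rL^{-r}$ for every $r$.
\end{lem}

\begin{proof}
Write $a_X=\sum_{i=0}^3a_X^{(i)}$, where $a_X^{(i)}$ annihilates $i$ particles with nonzero momentum. On $\cN\le4M$ we have
\begin{equation}\label{pieces}
\int V|a_X^{(i)}|^2\le C(1+\rho M)(H+1).
\end{equation}
For $i=0,1$ the left side is bounded by a constant. For $i=2$, Sobolev's inequality bounds it by $C\rho\,\cN\cK$. The case $i=3$ follows from the others by the triangle inequality.

Choose finitely many functions $f_0,f_1,\dots$ with values in $[0,1]$, supported in $[M/2,4M]$, equal to one on $[M,2M]$, and with Lipschitz constants $O(1/M)$. We require $f_k=1$ within distance $3$ of the support of $f_{k+1}$. Let $\Psi^{(m)}=1(\cN=m)\Psi$. For $f=f_{k+1}(\cN)$, the eigenvalue equation gives
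\[
\la f\Psi,(H-E)f\Psi\ra=-\frac12\sum_{|m-m'|\le3}\big(f(m)-f(m')\big)^2\la\Psi^{(m)},H\Psi^{(m')}\ra .
\]
Only the interaction contributes on the right. Put $y_k=\la f_k\Psi,(H+1)f_k\Psi\ra$. By Cauchy--Schwarz and \eqref{pieces}, the right side is at most $CM^{-2}(1+\rho M)y_k$. By the hypothesis, and since $\rho^2M\le1$, the left side is at least $c'\rho^2My_{k+1}$. Hence
\[
y_{k+1}\le C\big(L^2M^{-3}+LM^{-2}\big)y_k\le CL^{-1/4}y_k .
\]
As $y_0\le CN^3$, finitely many steps prove the claim.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCS} G. Basti, S. Cenatiempo, B. Schlein, A new second-order upper bound for the ground state energy of dilute Bose gases, Forum Math. Sigma 9 (2021).
\bibitem{BBCS} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, Bogoliubov theory in the Gross--Pitaevskii limit, Acta Math. 222 (2019).
\bibitem{BBCO} C. Brennecke, M. Brooks, C. Caraci, J. Oldenburg, A short proof of Bose--Einstein condensation in the Gross--Pitaevskii regime and beyond, Ann. Henri Poincar\'e (2025).
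\bibitem{BFS} B. Brietzke, S. Fournais, J. P. Solovej, A simple 2nd order lower bound to the energy of dilute Bose gases, Commun. Math. Phys. 376 (2020).
\bibitem{B1} M. Brooks, Diagonalizing Bose gases in the Gross--Pitaevskii regime and beyond, Commun. Math. Phys. (2025).
\bibitem{B2} M. Brooks, Second order energy expansion of Bose gases with three-body interactions, Forum Math. Sigma (2025), arXiv:2406.19886.
\bibitem{CLY} J. G. Conlon, E. H. Lieb, H.-T. Yau, The $N^{7/5}$ law for charged bosons, Commun. Math. Phys. 116 (1988).
\bibitem{FS} S. Fournais, J. P. Solovej, The energy of dilute Bose gases, Ann. of Math. 192 (2020).
\bibitem{JV} L. Junge, F. L. A. Visconti, Ground state energy of a dilute Bose gas with three-body hard-core interactions, arXiv:2406.09019.
\bibitem{LNSS} M. Lewin, P. T. Nam, S. Serfaty, J. P. Solovej, Bogoliubov spectrum of interacting Bose gases, Comm. Pure Appl. Math. 68 (2015).
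\bibitem{LS} E. H. Lieb, J. P. Solovej, Ground state energy of the one-component charged Bose gas, Commun. Math. Phys. 217 (2001).
\bibitem{LY} E. H. Lieb, J. Yngvason, Ground state energy of the low density Bose gas, Phys. Rev. Lett. 80 (1998).
\bibitem{NRT1} P. T. Nam, J. Ricaud, A. Triay, The condensation of a trapped dilute Bose gas with three-body interactions, Probab. Math. Phys. 4 (2023).
\bibitem{NRT2} P. T. Nam, J. Ricaud, A. Triay, Ground state energy of the low density Bose gas with three-body interactions, J. Math. Phys. 63 (2022), 071903.
\bibitem{NRT3} P. T. Nam, J. Ricaud, A. Triay, Dilute Bose gas with three-body interaction: recent results and open questions, J. Math. Phys. 63 (2022), arXiv:2202.13967.
\bibitem{TV} A. Triay, F. L. A. Visconti, Derivation of the 3D quintic Gross--Pitaevskii equation, arXiv:2602.06481.
\bibitem{Vi} F. L. A. Visconti, Ground state energy of the low density Bose gas with two-body and three-body interactions, arXiv:2402.05646.
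\bibitem{YY} H.-T. Yau, J. Yin, The second order upper bound for the ground energy of a Bose gas, J. Stat. Phys. 136 (2009).
\end{thebibliography}

\end{document}
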